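\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\md}{\operatorname{md}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\I}{\mathbf I}
\newcommand{\M}{\mathbf M}
\newcommand{\Mir}{\mathbf M^{\mathrm{ir}}}
\newcommand{\V}{\mathcal V}
\newcommand{\Rad}{\mathcal R}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\cur}[1]{[\![#1]\!]}
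\title[Thin domains are unique minimal fillings]{Thin Domains in Simple Manifolds Are Unique Minimal Fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q15, 53C23, 53C24}
\keywords{Metric currents, Ambrosio--Kirchheim mass, minimal fillings,
simple manifolds}
\begin{document}
\begin{abstract}
Burago and Ivanov conjectured that every simple Riemannian manifold is the
unique minimal filling of its boundary. We prove the conclusion of the
conjecture, among oriented fillings, for all domains of sufficiently small
volume in an arbitrary simple manifold. The shape and topology of the domain
are unrestricted, and the competitors may be any integral currents, measured
by inscribed Riemannian mass. We also treat the smaller ordinary
Ambrosio--Kirchheim mass. Every compact null set in a simple manifold has a
neighborhood in which all domains are unique minimal fillings for this mass.
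In particular, the Burago--Ivanov theorem on almost Euclidean metrics holds
for ordinary mass in the smooth topology.
\end{abstract}
\maketitle
\pagestyle{plain}

\section{Introduction}\label{sec:intro}
A Riemannian manifold with boundary is a minimal filling in the sense of
Gromov \cite{Gromov} if its volume cannot be lowered without shortening some
distance between boundary points. A compact manifold is \emph{simple} if its
boundary is strictly convex, any two points are joined by a unique geodesic,
and there are no conjugate points. Burago--Ivanov \cite{BI} conjectured that
every simple manifold is the unique minimal filling of its boundary. This
would imply Michel's boundary rigidity conjecture.

Minimality is known for discs competing with discs \cite{Ivanov}. For
competitors of arbitrary topology, the conjecture was proved near Euclidean
metrics \cite{BI}, near hyperbolic metrics \cite{BI2}, and near negatively
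curved symmetric metrics \cite{Ruan}. Recently, Hershko--Soldevilla
Estrada--Song \cite[Theorem~1.3]{HSS} obtained examples inside every simple
manifold. They showed that domains in a sufficiently thin tube around a
smooth compact orientable submanifold of positive codimension are unique
minimal fillings among orientable Riemannian manifolds.

When the competitors are the integral currents of Ambrosio--Kirchheim
\cite{AK}, there are several notions of volume. Ordinary mass $\M$ is induced
by Gromov's mass$^*$, and it is at most the inscribed Riemannian mass $\Mir$.
Both agree with volume on Riemannian manifolds. The Burago--Ivanov method is
adapted to $\Mir$. Basso--Creutz--Soultanis \cite{BCS} used it to prove that
Euclidean convex bodies are unique minimal fillings for $\Mir$, and asked
about uniqueness for $\M$. Jiang \cite{Jiang} answered this question. His
proof slices along Euclidean coordinates, and we know of no published
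version for curved manifolds.

We prove two theorems that hold in every simple manifold. Throughout,
$(M,g)$ is an oriented simple manifold of dimension $n\ge2$ with distance
$d$. A \emph{domain} $\Omega\subset M$ is the closure of a nonempty open set
with Lipschitz boundary. Its length metric is $d_\Omega\ge d$, which is
infinite between components. A \emph{filling} of $\partial\Omega$ consists of
a complete metric space $X$, a current $T\in\I_n(X)$, and a Lipschitz map
$\iota:\partial\Omega\to X$ with
\begin{equation}\label{eq:filling}
 \partial T=\iota_\#\partial\cur\Omega,\qquad
 d_X(\iota p,\iota p')\ge d(p,p')\quad(p,p'\in\partial\Omega).
\end{equation}
The filling is \emph{standard} if $\iota$ extends to a bi-Lipschitz bijection
$I:\Omega\to\spt T$ such that
\begin{equation}\label{eq:standard}
 I_\#\cur\Omega=T,\qquad
 d(x,x')\le d_X(Ix,Ix')\le d_\Omega(x,x').
\end{equation}
Such a map preserves lengths. It is an isometry if $\Omega$ is convex, and a
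Riemannian isometry if $T$ is the fundamental class of a Riemannian manifold.

\begin{theorem}\label{thm:main}
Let $Z\subset M$ be a compact set of measure zero. There is a neighborhood
$U$ of $Z$ such that, for every domain $\Omega\subset U$ and every filling of
$\partial\Omega$,
\[
 \M(T)\ge\vol(\Omega).
\]
Equality holds only for standard fillings.
\end{theorem}

For inscribed Riemannian mass, and hence for Riemannian competitors, only the
volume of the domain matters.

\begin{theorem}\label{thm:small}
There is $\varepsilon=\varepsilon(M,g)>0$ such that, for every domain
$\Omega\subset M$ with $\vol(\Omega)\le\varepsilon$ and every filling of
$\partial\Omega$,
\[
 \Mir(T)\ge\vol(\Omega).
\]
Equality holds only for standard fillings.
\end{theorem}

Each theorem contains the filling statement of \cite{HSS}, and neither
requires a submanifold along which to slice. The case where $Z$ is a point
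gives the following. For the Euclidean metric and convex $\Omega$ it is the
theorem of \cite{Jiang} in dimensions $n\ge2$.

\begin{corollary}\label{cor:flat}
Let $B\subset\R^n$ be a closed ball. If a metric $g$ on $B$ is sufficiently
close to the Euclidean metric in the $C^\infty$ topology, then the conclusion
of Theorem~\ref{thm:main} holds for every domain $\Omega\subset(B,g)$.
\end{corollary}

We do not prove the full conjecture, which concerns $\Omega=M$. We also do
not decide whether Theorem~\ref{thm:small} holds for $\M$.

The proof of Theorem~\ref{thm:main} is a curved form of Besicovitch's
inequality \cite{Bes}. Ordinary mass bounds the determinant of any $n$
differentials of $1$-Lipschitz functions. For each orthonormal frame we solve
$n$ equations built from boundary distances, and so obtain a map from the
filling to the ambient manifold. Each equation mixes the distances to the two
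ends of a geodesic, with a weight that increases along it. The derivative of
the weight lowers the Jacobian. Near a null set this derivative can be made
large in almost all directions, and the gain exceeds the curvature terms
after averaging over frames. The use of all frames at once is suggested by
\cite{Jiang}. For Theorem~\ref{thm:small} we combine a projection of the type
used in \cite{BI,BI2} with a small primitive of the volume form, which
replaces the compression step of those papers.

Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:weights}
and~\ref{sec:frames} construct the maps for ordinary mass.
Section~\ref{sec:small} treats small volume, and Section~\ref{sec:proof}
completes the proofs.

\section{Preliminaries on metric currents and distance functions}
\label{sec:prelim}
We follow the conventions of \cite{AK}. A current $T$ and a $1$-Lipschitz map
$F$ satisfy
\begin{equation}\label{eq:mass}
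 |T(f,\pi_1,\dots,\pi_n)|\le\prod_i\Lip(\pi_i)\int|f|\,d\|T\|,\qquad
 \|F_\#T\|\le F_\#\|T\|.
\end{equation}
An integral current is a sum $T=\sum_j(y_j)_\#\cur{m_j}$, where the charts
$y_j:K_j\to X$ are bi-Lipschitz maps on compact subsets of $\R^n$ with
disjoint images, and the $m_j$ are integer-valued. If $\md y_j$ denotes the
metric differential, then
\begin{equation}\label{eq:charts}
 \begin{gathered}
 \|T\|=\sum_j(y_j)_\#\bigl(|m_j|\Jac^*(\md y_j)\,\mathcal L^n\bigr),\\
 \Jac^*(\sigma)=\max\{|\det(\xi_1,\dots,\xi_n)|:
       \xi_i\in(\R^n)^*,\ |\xi_i|\le\sigma\}.
 \end{gathered}
\end{equation}
For $\|T\|^{\mathrm{ir}}$, one replaces $\Jac^*(\sigma)$ by the volume density
of the Euclidean norm $\ge\sigma$ whose unit ball is the John ellipsoid of
$\sigma$. We have $\|T\|\le\|T\|^{\mathrm{ir}}$; see
\cite[Sections~2.3--2.5]{BCS}.

A simple manifold lies in the interior of a slightly larger simple manifold
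$Y$, which is diffeomorphic to a ball \cite[Section~3.8]{PSU}. The distance
of $Y$ restricts to $d$ on $M$. We identify $Y$ with the closed unit ball of
$\R^n$ and fix a smaller concentric closed ball $Y_0$ with
$M\subset\inte Y_0$. The letters $c,C$ denote positive constants that depend
only on $Y$, $Y_0$ and $M$. For a filling of $\partial\Omega$ we have
$\iota(\partial\Omega)\subset\spt T$. The constancy theorem gives
\begin{equation}\label{eq:degree}
 F_\#T=\cur\Omega\quad\text{for every Lipschitz }F:\spt T\to Y
 \text{ with }F\circ\iota=\id.
\end{equation}

For $z=(x,v)$ in the unit tangent bundle $SY_0$, let $a(z),b(z)\in\partial Y$
be the backward and forward endpoints of its geodesic. These maps are smooth,
and $a(x,\cdot)$ is a diffeomorphism onto $\partial Y$. Let $\V$ be the
geodesic vector field and $\theta=\langle v,dx\rangle$ the contact form.
Since geodesics are minimizing and extend to $\partial Y$,
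\begin{equation}\label{eq:sup}
 d(x,x')=\max_{a\in\partial Y}|d(a,x)-d(a,x')|.
\end{equation}

Given a filling, define the McShane extensions
\begin{equation}\label{eq:phi}
 \varphi_a(y)=\min_{p\in\partial\Omega}\{d(a,p)+d_X(y,\iota p)\},
 \qquad a\in\partial Y,\ y\in X.
\end{equation}
They are $1$-Lipschitz in $a$ and in $y$. By \eqref{eq:filling},
\begin{equation}\label{eq:phi-prop}
 \varphi_a(\iota p)=d(a,p),\qquad \varphi_a(y)+\varphi_b(y)\ge d(a,b).
\end{equation}
For $z=(x,v)\in SY_0$ put
\begin{gather*}
 u^-(y,z)=\varphi_{a(z)}(y)-d(a(z),x),\qquad
 u^+(y,z)=\varphi_{b(z)}(y)-d(b(z),x),\\
 h=u^-+u^+=\varphi_a+\varphi_b-d(a,b)\ge0.
\end{gather*}

\begin{lemma}\label{lem:diff}
Let $K\subset\R^m$ be compact, and let $y:K\to X$ and $z:K\to SY_0$ be
Lipschitz. At almost every point of $K$,
\begin{equation}\label{eq:diff}
 d\bigl(u^\pm(y,z)\bigr)=\xi^\pm+z^*(\pm\theta+\lambda^\pm),
\end{equation}
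where $\xi^\pm\in(\R^m)^*$ and $\lambda^\pm\in T_z^*SY_0$ satisfy
\[
 |\xi^\pm|\le\md y,\qquad \lambda^\pm(\V)=0,\qquad |\lambda^\pm|\le C\sqrt h.
\]
For each fixed $y\in X$, the function $\sqrt{h(y,\cdot)}$ is $C$-Lipschitz.
\end{lemma}
\begin{proof}
We treat $u^-$; the other case is symmetric. Take a density point of $K$ at
which $z$ and $u^-(y,z)$ are differentiable and $y$ is metrically
differentiable. Let $y,z=(x,v),a,b$ denote the values there, and let $p$
attain the minimum in \eqref{eq:phi}. For $a'\in\partial Y$ put
\[
 \psi(a')=d(a',p)+d_X(y,\iota p)+\varphi_b(y)-d(a',b).
\]
Then $\psi\ge0$ by \eqref{eq:phi-prop}, and $\psi(a)=h$. The points $p$ and
$b$ are at distance at least $c$ from $a$. So the first two derivatives of
$\psi$ are bounded by $C$ on a ball of radius $c$ about $a$. Taylor's formula
in the direction $-\nabla\psi(a)$ gives $|d\psi(a)|^2\le Ch$. Let $\lambda^-$
be the pullback of $d\psi(a)$ by the map $z'\mapsto a(z')$. This map is
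constant along geodesics, so $\lambda^-(\V)=0$.

For all $y'$ and $z'=(x',v')$,
\[
 u^-(y',z')\le d(a(z'),p)-d(a(z'),x')+d_X(y,\iota p)+d_X(y,y'),
\]
with equality at $(y,z)$. The functions $d(\cdot,x)$ and $d(\cdot,b)$ have the
same differential at $a$, and $\nabla_xd(a,x)=v$. Hence the first two terms
on the right have total differential $\lambda^--\theta$ at $z$. It follows
that the covector $\xi^-$ defined by \eqref{eq:diff} is at most $\md y$. By
linearity, $|\xi^-|\le\md y$.

If $y$ is constant, adding the two formulas gives $|dh|\le C\sqrt h$ almost
everywhere. This proves the last assertion.
\end{proof}

\section{Weights along geodesics}\label{sec:weights}
For a function $\beta$ on $SY_0$, let $\Rad\beta(x,v)$ be the mean of
$\beta(x,w)$ over the unit vectors $w\perp v$. Spheres carry their uniform
probability measures.

\begin{lemma}\label{lem:weight}
Let $Z\subset M$ be compact and null, and let $\Lambda\ge1$, $\tau>0$. There
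are a neighborhood $U_0\subset Y_0$ of $Z$ and smooth functions
$k,\beta:SY_0\to[0,1]$ with $\beta(x,-v)=\beta(x,v)$ such that
\begin{align}
 \int_{S_xY}\beta(x,v)\,dv&<\tau &&(x\in Y_0),\label{eq:beta}\\
 \V k&\ge c\bigl(1+\Lambda(1-\beta+\Rad\beta)\bigr)&&\text{over }U_0.
 \label{eq:Vk}
\end{align}
\end{lemma}
\begin{proof}
Choose smooth functions $0\le\chi_j\le1$, compactly supported in $\inte Y_0$
and equal to $1$ near $Z$, that decrease to $\mathbf 1_Z$. Let $\gamma_z$ be
the maximal geodesic of $Y$ through $z$. Set
\[
 L_j(z)=\int_{\gamma_z}\chi_j,\qquad
 \beta_j=\frac{\Lambda L_j}{1+\Lambda L_j}.
\]
The functions $\beta_j$ are smooth, even, and constant along geodesics. They
decrease to a function $\beta_\infty$, which vanishes at $z$ whenever
$\gamma_z\cap Z$ has length zero.

Polar coordinates at $x$ show that $\beta_\infty(x,v)=0$ for almost every
$v$. Next fix a geodesic $\gamma$. Its focal points are isolated on each
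normal geodesic. Hence its normal exponential map is a local diffeomorphism
off a null set, and the preimage of $Z$ is null. By Fubini's theorem,
$\beta_\infty(\gamma(t),w)=0$ for almost every pair $(t,w)$ with
$\gamma(t)\in Y_0$ and $w\perp\gamma'(t)$. Thus the continuous functions
\[
 x\longmapsto\int_{S_xY}\beta_j\,dv,\qquad
 z\longmapsto\Lambda\int_{\gamma_z}\chi_j\,\Rad\beta_j
\]
decrease to zero on the compact sets $Y_0$ and $SY_0$. By Dini's theorem we
can fix $j$ for which the first is less than $\tau$ and the second is less
than $1$.

Write $\chi=\chi_j$ and $\beta=\beta_j$, let $D$ be the diameter of $Y$, and
put
\[
 q=\tfrac13\bigl(D^{-1}+\Lambda\chi(1-\beta)+\Lambda\chi\Rad\beta\bigr).
\]
Since $\int_{\gamma_z}\Lambda\chi(1-\beta)=\beta(z)<1$, the integral of $q$
over each geodesic is at most $1$. Define $k(z)$ as the integral of $q$ along
$\gamma_z$ from $a(z)$ to $z$. Then $0\le k\le1$ and $\V k=q$. Take for $U_0$
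the interior of $\{\chi=1\}$.
\end{proof}

\section{Coordinate maps and averaging over frames}\label{sec:frames}
Let $G=\mathrm{SO}(n)$, with Haar probability measure $de$. The Sobolev
inequality on $G$ provides an exponent $s\in[1,2)$ such that
\begin{equation}\label{eq:sobolev}
 \Bigl\|f-\int_Gf\Bigr\|_{L^2(G)}\le C\|df\|_{L^s(G)}.
\end{equation}
Define $s'$ by $1/s=1/2+1/s'$. We apply Lemma~\ref{lem:weight} with
$\tau=\Lambda^{-s'/2}$. The number $\Lambda$ is fixed in the proof of
Lemma~\ref{lem:average}. After that, $\delta>0$ is taken small in terms of
$k$ and $U_0$. \emph{The constants $c,C$ do not depend on $\Lambda$, $k$ or
$\delta$.}

In this section $\Omega$ lies within distance $\delta$ of $Z$, and $\spt T$ is
compact and lies within distance $\delta$ of $\iota(\partial\Omega)$. Put
\[
 w=(1-k)u^--ku^+.
\]
In the setting of Lemma~\ref{lem:diff}, and since $0\le k\le1$,
\begin{equation}\label{eq:dw}
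 \begin{gathered}
 d\bigl(w(y,z)\bigr)=\xi-z^*\eta,\qquad \eta=\theta+h\,dk-\lambda,\\
 |\xi|\le\md y,\qquad\lambda(\V)=0,\qquad|\lambda|\le C\sqrt h.
 \end{gathered}
\end{equation}
Here $\xi=(1-k)\xi^--k\xi^+$ and $\lambda=(1-k)\lambda^--k\lambda^+$.

A positive orthonormal frame field identifies the oriented orthonormal frame
bundle over $Y_0$ with $Y_0\times G$. Let $v_1(x,e),\dots,v_n(x,e)$ be the
frame corresponding to $(x,e)$, and set $z_i(x,e)=(x,v_i(x,e))$.

\begin{lemma}\label{lem:maps}
There is a Lipschitz map $P:\spt T\times G\to U_0$ such that
\begin{equation}\label{eq:system}
 w\bigl(y,z_i(P(y,e),e)\bigr)=0\quad(i=1,\dots,n),\qquad P(\iota p,e)=p.
\end{equation}
If $d_X(y,\iota p)\le\delta$, then $d(P(y,e),p)\le C\delta$. Moreover, the
functions
\[
 f_i(y,e)=\sqrt{h\bigl(y,z_i(P(y,e),e)\bigr)}
\]
satisfy $f_i^2\le C\delta$.
\end{lemma}
\begin{proof}
Let $d_X(y,\iota p)\le\delta$. By \eqref{eq:phi-prop},
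\begin{equation}\label{eq:rough}
 |u^\pm(y,(x,v))|\le\delta+d(x,p).
\end{equation}
Fix $e$ and consider $W(x)=\bigl(w(y,z_i(x,e))\bigr)_{i=1}^n$. By
\eqref{eq:dw}, almost everywhere
\[
 dW_i=-\langle v_i(x,e),dx\rangle+O\bigl(\sqrt h+h|dk|\bigr).
\]
Choose a radius $\varrho$, small in terms of $k$, and assume
$\delta\le\varrho$. On the coordinate ball of radius $\varrho$ about $p$, the
map $W$ is then the sum of the linear isomorphism
$-(\langle v_i(p,e),\cdot\rangle)_i$ and a map with arbitrarily small
Lipschitz constant. Also $|W(p)|\le C\delta$. If $\delta$ is small compared
with $\varrho$, the contraction principle gives a unique zero $P(y,e)$ in
this ball, at distance at most $C\delta$ from $p$.

Two admissible choices of $p$ are at distance at most $2\delta$, so they give
the same zero. The map $W$ is uniformly bi-Lipschitz in $x$ and Lipschitz in
$(y,e)$. Hence $P$ is Lipschitz. If $y=\iota p$, then $W(p)=0$. The bound on
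$f_i$ follows from \eqref{eq:rough}.
\end{proof}

Let $\theta_1,\dots,\theta_n$ be the canonical forms and $\omega_{jl}$ the
Levi-Civita connection forms on the frame bundle. Let $\mathfrak h$ be the
constant multiple of $\bigwedge_{j<l}\omega_{jl}$ that restricts to $de$ on
each fiber. Then
\begin{equation}\label{eq:liouville}
 \theta_1\wedge\dots\wedge\theta_n\wedge\mathfrak h=\vol\wedge\,de .
\end{equation}
Write $\Phi(y,e)=(P(y,e),e)$ and $P_e=P(\cdot,e)$. For fixed $y$, define $H$
by
\[
 \Phi(y,\cdot)^*\mathfrak h=H(y,e)\,de .
\]
Finally put $q_i=(\V k)(z_i\circ\Phi)$ and
\[
 \Theta=H-\frac14\sum_iq_if_i^2+C_0\sum_{i\ne j}f_if_j,
\]
where $C_0$ is the constant given by the next lemma.

\begin{lemma}\label{lem:jacobian}
For each $y$ and almost every $e$,
\begin{equation}\label{eq:deP}
 |d_eP|\le C\sum_if_i .
\end{equation}
There is $C_0$, depending only on $Y$, $Y_0$ and $M$, such that in every
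chart $y:K\to\spt T$ the density $J$ of $(P_e\circ y)^*\vol$ satisfies
\begin{equation}\label{eq:jac}
 |J|\le\Jac^*(\md y)\,\Theta\qquad\text{almost everywhere on }K\times G.
\end{equation}
\end{lemma}
\begin{proof}
Apply \eqref{eq:dw} to the $i$th equation in \eqref{eq:system}, on
$K\times G$. At almost every point we obtain covectors $\xi_i$ and
$\eta_i=z_i^*\eta$ with
\begin{equation}\label{eq:pull}
 \Phi^*\eta_i=\xi_i,\qquad|\xi_i|\le\md y .
\end{equation}
In particular, $\xi_i$ vanishes in the directions of $G$. Write
\[
 \eta_i=\sum_jA_{ij}\theta_j+\sum_{j<l}B_{ijl}\,\omega_{jl}.
\]
The horizontal vector dual to $\theta_i$ is mapped by $z_i$ to $\V$, and
$z_i^*\theta=\theta_i$. For small $\delta$ we have $f_i|dk|\le1$. Therefore
\begin{equation}\label{eq:A}
 A_{ii}=1+q_if_i^2,\qquad |A_{ij}|\le Cf_i\ \ (j\ne i),\qquad
 |B_{ijl}|\le Cf_i .
\end{equation}

The same argument with $y$ constant gives $\Phi(y,\cdot)^*\eta_i=0$ for almost
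every $e$. By \eqref{eq:A},
\[
 |d_eP|\le C\sum_if_i\,(1+|d_eP|).
\]
Since $f_i^2\le C\delta$, this proves \eqref{eq:deP}. Also $H=1+O(|d_eP|)$, so
$\frac12\le H\le2$.

By \eqref{eq:liouville},
$\eta_1\wedge\dots\wedge\eta_n\wedge\mathfrak h=\det A\,\vol\wedge\,de$. Pull
this identity back by $\Phi$. Using \eqref{eq:pull} on the left, we get
\[
 \det(\xi_1,\dots,\xi_n)\,H=J\det A .
\]
Every permutation other than the identity selects off-diagonal entries from
at least two rows of $A$. Hence
\[
 \det A\ge1+\sum_iq_if_i^2-C\sum_{i\ne j}f_if_j .
\]
Both sums are nonnegative, and they are small when $\delta$ is small. Thus
$0<H/\det A\le\Theta$ for a suitable $C_0$. Now \eqref{eq:jac} follows from
\eqref{eq:charts}.
\end{proof}

\begin{lemma}\label{lem:average}
If $\Lambda$ is sufficiently large and then $\delta$ is sufficiently small,
every $y\in\spt T$ satisfies
\[
 \int_G\Theta(y,e)\,de\le1-c\,\E(y),\qquad
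 \E(y):=\sum_i\int_Gf_i(y,e)^2\,de .
\]
\end{lemma}
\begin{proof}
Fix $y$. Let $o=\int_GP(y,e)\,de$ be the mean in coordinates, and let
$\Delta=\|P-o\|_{L^2(G)}$. We freeze the weights at $o$ by writing
\[
 \bar z_i=z_i(o,e),\qquad\beta_i=\beta(\bar z_i),\qquad
 \G=\sum_i\int_G\bigl(1-\beta+\Rad\beta\bigr)(\bar z_i)\,f_i^2\,de .
\]
We have $|P-o|\le C\delta$, and $\V k$ is continuous and positive on $U_0$.
For small $\delta$, \eqref{eq:Vk} therefore gives
\begin{equation}\label{eq:gain}
 \sum_i\int_Gq_if_i^2\,de\ge c\,(\E+\Lambda\G).
\end{equation}

We first estimate $\Delta$. By H\"older's inequality and \eqref{eq:beta},
\[
 \|f_i\|_s\le\|(1-\beta_i)f_i\|_2+\|\beta_i\|_{s'}\|f_i\|_2
 \le\G^{1/2}+\Lambda^{-1/2}\E^{1/2}.
\]
Together with \eqref{eq:sobolev} and \eqref{eq:deP}, this yields
\begin{equation}\label{eq:Delta}
 \Delta^2\le C(\G+\E/\Lambda).
\end{equation}

Next consider $H$. Let $\Psi(t,e)=((1-t)o+tP(y,e),e)$ for $0\le t\le1$. By the
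structure equations, $d\mathfrak h$ is a sum of products of one curvature form
and connection forms. The terms $\omega_{jm}\wedge\omega_{ml}$ drop out,
because each such product repeats a factor. Curvature forms are horizontal,
so $|\Psi^*d\mathfrak h|\le C|P-o|\,|d_eP|$. Stokes' theorem and
\eqref{eq:deP} give
\begin{equation}\label{eq:holonomy}
 \int_GH\,de\le1+C\Delta\,\E^{1/2}.
\end{equation}

It remains to bound the mixed terms. For $i\ne j$, write
$f_if_j=(1-\beta_i)f_if_j+\beta_if_if_j$. Then
\[
 \int_Gf_if_j\,de\le
 \E^{1/2}\Bigl(\G^{1/2}+\Bigl(\int_G\beta_if_j^2\,de\Bigr)^{1/2}\Bigr).
\]
Put $\bar f_j=\sqrt{h(y,\bar z_j)}$. By Lemma~\ref{lem:diff},
$|f_j-\bar f_j|\le C|P-o|$. The function $\bar f_j$ depends only on the $j$th
vector of the frame. The conditional mean of $\beta_i$ given that vector is
$\Rad\beta(\bar z_j)$; for $n=2$ this uses that $\beta$ is even. Since
$0\le\beta,\Rad\beta\le1$,
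\[
 \int_G\beta_if_j^2\,de
 \le2\int_G\Rad\beta(\bar z_j)\,\bar f_j^{\,2}\,de+C\Delta^2
 \le4\G+C\Delta^2 .
\]
Combining these bounds with \eqref{eq:Delta} and \eqref{eq:holonomy}, we
obtain
\begin{align*}
 \int_G\Bigl(H+C_0\sum_{i\ne j}f_if_j\Bigr)de
 &\le1+C\E^{1/2}(\G+\E/\Lambda)^{1/2}\\
 &\le1+C\Lambda^{-1/2}(\E+\Lambda\G).
\end{align*}
For large $\Lambda$, the last term is at most one eighth of the right side of
\eqref{eq:gain}. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:near}
For each compact null set $Z\subset M$ there is $\delta>0$ with the following
property. Suppose that $\Omega$ lies within distance $\delta$ of $Z$, and that
$\spt T$ is compact and lies within distance $\delta$ of
$\iota(\partial\Omega)$. Then $\M(T)\ge\vol(\Omega)$. If equality holds, there
is a $1$-Lipschitz map $F:\spt T\to Y$ with $F\circ\iota=\id$.
\end{proposition}
\begin{proof}
By \eqref{eq:system} and \eqref{eq:degree}, $(P_e)_\#T=\cur\Omega$ for every
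$e$. Evaluate this current on the volume form and average over $G$. By
\eqref{eq:charts}, Fubini's theorem, and Lemmas~\ref{lem:jacobian}
and~\ref{lem:average},
\[
 \vol(\Omega)\le\int\!\!\int_G\Theta\,de\,d\|T\|\le\M(T)-c\int\E\,d\|T\|.
\]
Suppose that $\M(T)=\vol(\Omega)$. The $f_i$ are continuous, so they vanish on
$\spt T\times G$. By \eqref{eq:deP}, $P(y,e)$ is independent of $e$; call it
$F(y)$. Both $w$ and $h$ vanish at $(y,z)$ for every $z\in S_{F(y)}Y$, and
hence so does $u^-=w+kh$. Thus $\varphi_a(y)=d(a,F(y))$ for all
$a\in\partial Y$. By \eqref{eq:sup}, $F$ is $1$-Lipschitz.
\end{proof}

\section{A calibration for domains of small volume}\label{sec:small}
Fix a smooth volume element $da$ on $\partial Y$, and write
$N_a(x)=\nabla_xd(a,x)$. Let $\nu_x=\rho(x,a)\,da$ be the image of the uniform
measure of $S_xY$ under $a(x,\cdot)$. Then
\begin{equation}\label{eq:visual}
 n\int N_a\otimes N_a\,d\nu_x=\id,\qquad\operatorname{div}_x(\rho N_a)=0 .
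\end{equation}
The second identity is Liouville's theorem in the coordinates $(x,a)$, in
which the geodesic flow has velocity $(N_a,0)$.

The map $x\mapsto d(\cdot,x)$ is a smooth embedding of $\inte Y$ in the
Hilbert space $L^2(\partial Y)$. By \eqref{eq:visual}, the functions $u$ with
$\int u_aN_a(x)\,d\nu_x=0$ form a complement to its tangent space at $x$. The
tubular neighborhood theorem gives a tube over a neighborhood of $Y_0$ in
which each $\varphi$ is uniquely written as
\begin{equation}\label{eq:tube}
 \varphi_a=d(a,Q)+u_a,\qquad\int u_aN_a(Q)\,d\nu_Q=0 .
\end{equation}
The point $Q$ and the function $r^2=n\int u_a^2\,d\nu_Q$ are smooth in
$\varphi$, with bounded first derivatives. For small $r_0$, the tube contains
the set where $Q\in Y_0$ and $r\le2r_0$. The next lemma is a variant of the
Jacobian estimates in \cite{BI,BI2}.

\begin{lemma}\label{lem:projection}
Let $\varphi$ lie in the tube, with $Q\in Y_0$ and $r\le r_0$. Let
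$\xi=(\xi_a):\R^n\to L^2(\partial Y)$ be linear, with Euclidean norm
$|\xi_a|\le1$ for almost every $a$. If $r_0$ is small, there is
$\sigma\in[0,\sqrt n]$ such that
\begin{gather*}
 |dQ\circ\xi|\le C,\qquad |d(r^2)\circ\xi|\le2r\sigma+Cr^2,\\
 |\det(dQ\circ\xi)|\le(1+Cr^2)(1-\sigma^2/n).
\end{gather*}
\end{lemma}
\begin{proof}
All fields are evaluated at $Q$. Set
\[
 B=n\int N_a\otimes\xi_a\,d\nu_Q,\qquad
 \sigma^2=n\int|\xi_a-B^{\mathsf T}N_a|^2\,d\nu_Q .
\]
By \eqref{eq:visual},
$|B|_{\mathrm{HS}}^2+\sigma^2=n\int|\xi_a|^2\,d\nu_Q\le n$. The
arithmetic-geometric mean inequality gives
\[
 |\det B|\le(1-\sigma^2/n)^{n/2}\le1-\sigma^2/n .
\]
Differentiating the second equation in \eqref{eq:tube}, we get
\[
 (\id-R)\,dQ\circ\xi=B,\qquad R=n\int u_a\nabla(\rho N_a)\,da .
\]
We have $|R|\le Cr$, and $\operatorname{tr}R=0$ by \eqref{eq:visual}. Hence
$\det(\id-R)=1+O(r^2)$. This proves the first and third bounds. Since $u$ is
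orthogonal to the components of $N_a$,
\[
 d(r^2)\circ\xi=2n\int u_a(\xi_a-B^{\mathsf T}N_a)\,d\nu_Q+O(r^2).
\]
The second bound follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}\label{prop:small}
If $\vol(\Omega)$ is sufficiently small, every filling satisfies
$\Mir(T)\ge\vol(\Omega)$. If equality holds, there is a $1$-Lipschitz map
$F:\spt T\to Y$ with $F\circ\iota=\id$.
\end{proposition}
\begin{proof}
Fix $r_0$ so that the factor $1+Cr^2$ in Lemma~\ref{lem:projection} is at
most $1+t/2$, where $t=r^2/r_0^2$.

We first construct a small primitive. Fix a smooth cutoff $\kappa$, compactly
supported in $\inte Y_0$ and equal to $1$ near $M$. Choose a smooth
$0\le\vartheta_0\le1$, equal to $1$ on $\Omega$ and supported in the interior
of $\{\kappa=1\}$, with $\int\vartheta_0\vol\le2\vol(\Omega)$. In coordinates,
let $V$ be the gradient of the Newtonian potential of
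$\vartheta_0\sqrt{\det g}$. Its kernel is bounded by $C|x|^{1-n}$, so
\[
 |V|\le C\epsilon,\qquad\epsilon:=\vol(\Omega)^{1/n}.
\]
Let $\alpha$ be the contraction of $dx^1\wedge\dots\wedge dx^n$ with
$\kappa V$. For small $\epsilon$,
\begin{equation}\label{eq:alpha}
 |\alpha|\le C\epsilon,\qquad d\alpha=\vartheta\vol,\qquad|\vartheta|\le1,
 \qquad\vartheta=1\text{ on }\Omega .
\end{equation}

On $L^2(\partial Y)$ define
\[
 \omega=d\bigl((1-t)_+^2\,Q^*\alpha\bigr).
\]
The primitive is $C^1$ after extension by zero. We redefine $t=1$ outside the
part of the tube where $Q\in Y_0$ and $r<r_0$; there $\omega=0$. For $\xi$ as
in Lemma~\ref{lem:projection}, \eqref{eq:alpha} gives
\begin{align*}
 |\xi^*\omega|
 &\le(1-t)^2\Bigl(1+\frac t2\Bigr)\Bigl(1-\frac{\sigma^2}n\Bigr)
    +C\epsilon(1-t)\Bigl(\frac{\sqrt t\,\sigma}{r_0}+t\Bigr)\\
 &\le(1-t)^2\Bigl(1+\frac t2\Bigr)
    +C\Bigl(\frac{\epsilon^2}{r_0^2}+\epsilon\Bigr)t .
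\end{align*}
The first term in the last line is at most $1-t$. Hence
\begin{equation}\label{eq:comass}
 |\xi^*\omega|\le1-t/2
\end{equation}
if $\epsilon$ is small.

Now let $\varphi:X\to L^2(\partial Y)$ be the Lipschitz map \eqref{eq:phi}.
The primitive of $\omega$ is a finite sum of terms
$\pi_0\,d\pi_1\wedge\dots\wedge d\pi_{n-1}$ with bounded Lipschitz $\pi_i$.
Indeed, we may multiply the coordinates of $Q$ by a cutoff that is $1$ near
the support of the primitive. On $\iota(\partial\Omega)$ we have $r=0$ and
$Q\circ\varphi\circ\iota=\id$. By the definition of the boundary,
\[
 (\varphi_\#T)(\omega)=\int_{\partial\Omega}\alpha=\vol(\Omega).
\]
In a chart $y$ of $T$, the map $\varphi\circ y$ is differentiable almost
everywhere. Its derivative satisfies $|\xi_a|\le\md y$ for almost every $a$,
since each $\varphi_a$ is $1$-Lipschitz. Thus $|\xi_a|\le1$ for the inscribed
Euclidean structure, and \eqref{eq:comass} yields
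\[
 \vol(\Omega)\le\Mir(T)-\frac12\int t\circ\varphi\,d\|T\|^{\mathrm{ir}} .
\]
In the case of equality, $\varphi(y)$ belongs to the compact set
$\{d(\cdot,x):x\in Y_0\}$ for almost every $y$, and hence for every
$y\in\spt T$. Write $\varphi(y)=d(\cdot,F(y))$. By \eqref{eq:sup}, $F$ is
$1$-Lipschitz, and $F\circ\iota=\id$.
\end{proof}

\section{Proof of the rigidity theorems}\label{sec:proof}
The following Lipschitz-volume statement is close to those of
\cite{BCS,DNP,Zust}. We include a proof, since we assume nothing about the
boundary mass.

\begin{lemma}\label{lem:rigid}
Suppose that a filling satisfies $\M(T)\le\vol(\Omega)$ and admits a
$1$-Lipschitz map $F:\spt T\to Y$ with $F\circ\iota=\id$. Then it is standard.
\end{lemma}
\begin{proof}
By \eqref{eq:degree} and \eqref{eq:mass}, $F_\#T=\cur\Omega$ and
$F_\#\|T\|=\vol|_\Omega$. Disintegrate $\|T\|=\int_\Omega\mu_x\,d\vol(x)$ into
probability measures on the fibers of $F$. For a Borel set $A$, the current
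$F_\#(T\llcorner A)$ has an integer-valued density $m_A$, and
$|m_A(x)|\le\mu_x(A)$ almost everywhere by \eqref{eq:mass}. Since
$m_A+m_{X\setminus A}=1$ on $\Omega$, we get
\[
 \mu_x(A)=m_A(x)\in\{0,1\}\qquad\text{for almost every }x\in\Omega .
\]
Apply this to a countable base of $\spt T$. It follows that $\mu_x$ is a unit
atom at a point $I(x)$. Moreover, $F_\#(T\llcorner\psi)$ has density
$\psi\circ I$ for every bounded Borel function $\psi$.

Let $\psi$ be bounded and $1$-Lipschitz. Near a point of $\inte\Omega$, take
normal coordinates $x^1,\dots,x^n$ and extend them to $(1+\epsilon)$-Lipschitz
functions on $Y$. Let $\zeta$ be a test function supported near that point.
Then $\zeta\circ F$ vanishes on $\spt\partial T$, so
\begin{align*}
 \int(\psi\circ I)\,\partial_1\zeta\,dx
 &=T(\psi,\zeta\circ F,x^2\circ F,\dots,x^n\circ F)\\
 &=-T(\zeta\circ F,\psi,x^2\circ F,\dots,x^n\circ F).
\end{align*}
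By \eqref{eq:mass}, the absolute value is at most
$(1+\epsilon)^{n-1}\int|\zeta|\,d\vol$. Rotating the coordinates and letting
$\epsilon\to0$, we obtain $|\nabla(\psi\circ I)|\le1$ in $\inte\Omega$.

Let $\psi$ run through truncated distance functions from a countable dense
subset of $\spt T$. Then $I$ is $1$-Lipschitz, off a null set, for the length
metric of $\inte\Omega$. Curves in a Lipschitz domain can be pushed into its
interior with arbitrarily small change in length. Thus $I$ has a
representative on $\Omega$ that is $1$-Lipschitz for $d_\Omega$, and hence
Lipschitz for $d$. We have $F\circ I=\id$ and $I_\#(\vol|_\Omega)=\|T\|$, so
$I(\Omega)=\spt T$ and $I=F^{-1}$. Therefore $I$ extends $\iota$ and satisfies
\eqref{eq:standard}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the standard fact that a minimizer of small mass stays near its
boundary; compare \cite[Section~4]{HSS}. Let $\delta$ be given by
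Proposition~\ref{prop:near}, and let $U$ be a neighborhood of $Z$ within
distance $\delta$ of $Z$. Suppose that $\Omega\subset U$ and
$\M(T)\le\vol(\Omega)$.

Let $E\supset\partial\Omega$ be the injective hull of $(\partial\Omega,d)$. It
is compact, and it is a $1$-Lipschitz retract of a Banach space \cite{Lang}.
By \cite{Wenger}, every integral $(n-1)$-cycle $S'$ in $E$ bounds an integral
current of mass at most $\gamma_n\M(S')^{n/(n-1)}$. By \eqref{eq:filling},
$\iota^{-1}$ extends to a $1$-Lipschitz map $j:X\to E$. The compactness and
closure theorems \cite[Theorems~5.2 and~8.5]{AK} give a current $S\in\I_n(E)$
of least mass with boundary $\partial\cur\Omega$. It satisfies
\[
 \M(S)\le\M(j_\#T)\le\M(T)\le\vol(\Omega).
\]

For any such minimizer, put
$m(r)=\|S\|(\{\operatorname{dist}(\cdot,\partial\Omega)>r\})$. For almost every
$r>0$, the restriction of $S$ to this set is integral and has boundary mass at
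most $-m'(r)$. Minimality gives
\[
 m(r)\le\gamma_n(-m'(r))^{n/(n-1)}.
\]
As $m$ is nonincreasing, it vanishes for $r\ge C\vol(\Omega)^{1/n}$. Since $Z$
is null, we may shrink $U$ so that $C\vol(U)^{1/n}\le\delta$.
Proposition~\ref{prop:near} then applies to $S$ and gives
$\M(S)\ge\vol(\Omega)$.

It follows that $\M(T)=\vol(\Omega)$, which proves the inequality, and that
$j_\#T$ is itself a minimizer. By \eqref{eq:mass}, $\|j_\#T\|=j_\#\|T\|$, so
$j(\spt T)\subset\spt j_\#T$. Proposition~\ref{prop:near} gives a
$1$-Lipschitz map $F':\spt j_\#T\to Y$ that is the identity on
$\partial\Omega$. Apply Lemma~\ref{lem:rigid} to $F=F'\circ j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
The inequality is Proposition~\ref{prop:small}. In the case of equality,
$\M(T)\le\Mir(T)=\vol(\Omega)$, and Lemma~\ref{lem:rigid} applies to the map
given by that proposition.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flat}]
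Let $M$ and $Y$ be concentric Euclidean balls, and let $Z$ be their center.
The neighborhood $U$ in Theorem~\ref{thm:main} can be chosen to serve all
metrics on $Y$ in a $C^\infty$ neighborhood of the Euclidean one. Indeed,
these metrics are simple on $M$ and $Y$. The constants $c,C$ depend on
finitely many derivatives of the distance, the endpoint maps and the
connection on compact sets where these are smooth. So they are uniform in the
neighborhood, and so is $\Lambda$. The cutoff $\chi$ in Lemma~\ref{lem:weight}
is subject to two strict inequalities, which persist for nearby metrics. The
resulting function $k$ varies continuously in $C^\infty$, so $\delta$ and $U$
are uniform as well.

Fix a homothety that carries $B$ into $U$. A metric close to the Euclidean one
on $B$ extends, with small norm of the difference, to a metric on $\R^n$ that
is Euclidean outside the double of $B$. After applying the homothety and
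rescaling, its restriction to $Y$ lies in the neighborhood just described,
and the image of $B$ is convex for it. The conclusion of
Theorem~\ref{thm:main} is invariant under rescaling.
\end{proof}

\end{document}
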